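\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ti}{t_{\mathrm{ind}}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Maximum induced densities are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How large can the density of induced copies of a graph $H$ be in a large
graph, whose edge density may also be prescribed? Hatami and Norine showed
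that no algorithm solves such problems for arbitrary signed combinations of
graphs. We prove that a single graph is enough: it is undecidable whether the
inducibility of a given graph is at most a given rational number. The same
holds when the edge density is prescribed.
\end{abstract}

\maketitle

\section{Introduction}

Ahlswede and Katona~\cite{AK} determined how many two-edge paths fit into a
graph of given order and size. Reiher and Wagner~\cite{RW} later found the
asymptotic answer for the star $S_k$ with any number $k$ of edges. Their result
is stated for {\it graphons}, that is, symmetric measurable functions
$W\colon[0,1]^2\to[0,1]$. We write $t(H,W)$ for the homomorphism density of a
graph $H$ in $W$ and refer to~\cite{Lov} for background.

\begin{thm}[\cite{RW}]
Put $\eta=1-\sqrt{1-\gamma}$. The largest value of $t(S_k,W)$ among graphons
with $t(K_2,W)=\gamma$ is
$\max\bigl(\gamma^{(k+1)/2},\,\eta+(1-\eta)\eta^k\bigr)$.
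\end{thm}

They also drew attention to the same problem for an arbitrary graph $H$.
It has since been solved for paths with an even number of
edges~\cite{Nagy,YZ}. Blekherman and Patel~\cite{BP} proved that threshold
graphons always suffice. Day and Sarkar~\cite{DS} conjectured that three steps
suffice, and Zeng~\cite{Zeng} confirmed this asymptotically as $\gamma\to0$.
A description of this kind reduces the problem, for every $H$, to a finite
computation.

This article is about the existence of such a general solution when copies are
required to be induced. Let
\[
 \ti(H,W)=\int_{[0,1]^{V(H)}}\prod_{uu'\in E(H)}W(x_u,x_{u'})
 \prod_{uu'\in E(\overline H)}\bigl(1-W(x_u,x_{u'})\bigr)\dd x\,.
\]
Denote by $I(H)$ the maximum of $\ti(H,W)$ over all graphons, and by
$I(H,\gamma)$ the maximum over those of edge density $\gamma$. The number
$I(H)\,|V(H)|!/|\mathrm{Aut}(H)|$ is the {\it inducibility} of $H$, introduced
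by Pippenger and Golumbic~\cite{PG} in 1975. The systematic study of
$I(H,\gamma)$ was begun by Liu, Mubayi and Reiher~\cite{LMR}.

There are exact results on the inducibility of complete bipartite
graphs~\cite{BS}, Tur\'an graphs~\cite{LMZ}, the five-cycle~\cite{BHLP}, large
balanced blow-ups~\cite{HHN}, almost all graphs~\cite{Yus}, and many small
graphs~\cite{Six}. No general method is known. For arbitrary linear
combinations of densities there can be none.

\begin{thm}[Hatami and Norine~\cite{HN}]\label{thm:HN}
It is undecidable whether given graphs $H_1,\dots,H_r$ and integers
$c_1,\dots,c_r$ satisfy $\sum_i c_it(H_i,W)\ge0$ for all graphons $W$.
\end{thm}

The proof of Theorem~\ref{thm:HN} writes a Diophantine equation into the
coefficients $c_i$. An inducibility problem has only one graph and no
coefficients, so that theorem does not apply to it. Our main result says that
Diophantine equations can be encoded nevertheless.

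\begin{thm}\label{thm:main}
There is an algorithm that turns every polynomial
$Q\in\mathbb Z[y_1,\dots,y_k]$ into a graph $H$ and two rational numbers
$\gamma$, $\rho$ with the following properties.
\begin{enumerate}
\item[(i)] If $Q$ has no zero in $\mathbb N_0^k$, then $I(H)=I(H,\gamma)=\rho$.
\item[(ii)] If $Q$ has a zero in $\mathbb N_0^k$, then $I(H)\ge I(H,\gamma)>\rho$.
\end{enumerate}
\end{thm}

By Matiyasevich's theorem~\cite{Mat}, no algorithm decides whether an integer
polynomial has a zero in nonnegative integers. This gives the result announced
in the title.

\begin{cor}
No algorithm decides whether the inducibility of a given graph is at most a
given rational number, and none decides whether it equals that number. The
same is true for $I(H,\gamma)$, with a rational $\gamma$ as part of the input.
\end{cor}

A true inequality $I(H)>\rho$ is always witnessed by the graphon of a finite
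graph. If every true equation $I(H)=\rho$ had a proof in a consistent theory
such as ZFC, we could tell the two cases of Theorem~\ref{thm:main} apart by
searching for a proof and a witness simultaneously. Hence we also obtain

\begin{cor}
If ZFC is consistent, then there are a graph $H$ and a rational number $\rho$
such that $I(H)=\rho$ is true but cannot be proved in ZFC.
\end{cor}

In particular, for some graph with rational inducibility, no finite flag
algebra calculation~\cite{Raz} and no stability argument yields the exact value.

The idea of the proof is to replace coefficients by multiplicities. The
graph $H$ has many components, each containing a small bipartite graph, and the
frequencies of these bipartite graphs store a linear inequality. Since the
components can be embedded in any order, the density of $H$ becomes a
permanent. In Section~\ref{sec:cond} we construct $H$ and formulate a condition
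on the frequencies. In Section~\ref{sec:main} we determine $I(H)$ under this
condition. In Section~\ref{sec:dioph} we obtain frequencies from $Q$ that satisfy
the condition precisely when $Q$ has no zero.

\begin{rem}
The theorem concerns exact values. The weak regularity lemma allows one to
approximate $I(H)$ to any given accuracy. Our proof also depends on the
non-edges of $H$, and it says nothing about the non-induced problem
from~\cite{RW}.
\end{rem}

\section{A condition on weightings}\label{sec:cond}

A {\it kernel} is a measurable function $U\colon[0,1]^2\to[-1,1]$, which need
not be symmetric. For a bipartite graph $G$ whose two sides are designated as
rows and columns we put
$t(G,U)=\int\prod_{ij\in E(G)}U(x_i,y_j)\dd x\dd y$.

Fix $v\ge2$ and let $\Omega=\{-1,1\}^{v\times v}$. A kernel $U$ generates a
random matrix $\omega\in\Omega$ as follows. Choose
$x_1,\dots,x_v,y_1,\dots,y_v\in[0,1]$ uniformly and independently, and then
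choose the entries $\omega_{ij}$ independently with means $U(x_i,y_j)$. We write
$\E_U$ for the expectation in this experiment, so $\E_0$ refers to the uniform
distribution. The probability of $\omega$ is $2^{-v^2}X_U(\omega)$, where
\begin{equation}\label{eq:X}
 X_U=\sum_{G\subseteq[v]\times[v]}t(G,U)\chi_G
 \qquad\text{and}\qquad
 \chi_G(\omega)=\prod_{ij\in G}\omega_{ij}\,.
\end{equation}
Notice that $X_0=1$ and $\E_U\chi_G=t(G,U)$.

A {\it weighting} is a probability distribution $\mu$ on $\Omega$ whose values
are positive and rational. Inner products and norms of functions on $\Omega$ are
taken in $L^2(\mu)$. The {\it deficit} of a kernel is
\[
 d(U)=1-\langle X_U,1\rangle\,.
\]

Let $M$ be a common denominator of the values of $\mu$. Fix a list
$\omega^1,\dots,\omega^M$ in which every $\omega\in\Omega$ occurs $M\mu(\omega)$
times, and let $J_1,\dots,J_M$ be a uniformly random rearrangement of this list.
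For functions $Z_1,\dots,Z_M$ on $\Omega$ we define the normalised permanent
\[
 \Pi(Z_1,\dots,Z_M)=\E\prod_{i=1}^M Z_i(J_i)\,.
\]

For an odd integer $N\ge3$ we now construct a graph $H=H(\mu,M,N)$ on
$n=M(3N+2v)$ vertices. It has $M$ components, and the $i^{\text{th}}$ of them
is built as follows.
\begin{itemize}
\item Take cliques $C_{i,1}$, $C_{i,2}$, $C_{i,3}$ of size $N$ and independent
 sets $C_{i,4}$, $C_{i,5}$ of size $v$.
\item Join $C_{i,2}$ completely to $C_{i,1}$, $C_{i,3}$ and $C_{i,4}$.
\item Join $C_{i,5}$ completely to $C_{i,1}$ and $C_{i,3}$.
\item Regard $C_{i,4}$ as the rows and $C_{i,5}$ as the columns of $\omega^i$,
 and insert an edge for every entry $+1$.
\end{itemize}
The classes are indexed by $\cI=[M]\times[5]$, and $n_\kappa$ denotes the size
of $C_\kappa$. The indices in $\cL=[M]\times[3]$ and their classes are
{\it large}, and the others are {\it small}. We put $\ell=|\cL|=3M$.

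Let $\Gamma(\kappa)$ be the set of those $\lambda\in\cL$ for which any two
distinct vertices from $C_\kappa$ and $C_\lambda$ are adjacent. Within one
component these sets are
\[
 \{1,2\},\quad\{1,2,3\},\quad\{2,3\},\quad\{2\},\quad\{1,3\}\,,
\]
so $\Gamma$ is injective. A {\it symmetry} is a permutation $\sigma$ of $\cI$
that permutes the components and exchanges the labels $1$ and $3$ in some of
them. There are $2^MM!$ symmetries, and they satisfy
$\Gamma(\sigma\kappa)=\sigma\Gamma(\kappa)$.

\begin{obs}\label{obs:sym}
Suppose that $\sigma\colon\cL\to\cL$ satisfies
$\lambda\in\Gamma(\lambda')\Leftrightarrow\sigma\lambda\in\Gamma(\sigma\lambda')$
whenever $\lambda\ne\lambda'$. Then $\sigma$ extends to a symmetry.
\end{obs}

Indeed, the equivalence is trivially true for $\lambda=\lambda'$ as well. So
$\sigma$ is injective, because $\Gamma$ is. It is therefore an automorphism of a
disjoint union of $M$ paths on three vertices.

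A graphon $W$ is {\it clean} with respect to a measurable partition
$(V_\kappa)_{\kappa\in\cI}$ of $[0,1]$ if on every rectangle
$V_\kappa\times V_{\kappa'}$ it is identically $1$ or identically $0$, according
to the adjacency of $C_\kappa$ and $C_{\kappa'}$ in $H$. This includes the case
$\kappa=\kappa'$. The only exceptions are the {\it free} rectangles
$V_{i,4}\times V_{i,5}$ and their transposes, where $W$ is arbitrary. If all parts
have positive measure, then after normalising the measures we may view the
restriction of $2W-1$ to $V_{i,4}\times V_{i,5}$ as a kernel $U_i$.

Call $x\in[0,1]^{V(H)}$ {\it proper} if there is a symmetry $\sigma$ such that
$x_u\in V_{\sigma\kappa}$ whenever $u\in C_\kappa$. If $W$ is clean, the proper
points contribute exactly
\begin{equation}\label{eq:clean}
 \rho\cdot\prod_{\kappa\in\cI}\Bigl(\frac{n|V_\kappa|}{n_\kappa}\Bigr)^{n_\kappa}
 \cdot\Pi(X_{U_1},\dots,X_{U_M})
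\end{equation}
to $\ti(H,W)$, where $|\cdot|$ is Lebesgue measure and
\begin{equation}\label{eq:rho}
 \rho=2^MM!\,2^{-v^2M}\Bigl(\frac Nn\Bigr)^{3MN}\Bigl(\frac vn\Bigr)^{2Mv}.
\end{equation}
By the inequality between arithmetic and geometric means, the middle factor
of~\eqref{eq:clean} is at most $1$. It equals $1$ if $|V_\kappa|=n_\kappa/n$ for
all $\kappa$. If in addition every $U_i$ has integral zero, then $W$ has edge
density
\begin{equation}\label{eq:gamma}
 \gamma=M(7N^2+6Nv+v^2)/n^2\,.
\end{equation}
Taking $U_2=\dots=U_M=0$ and using $\Pi(X_U,1,\dots,1)=1-d(U)$ we get

\begin{obs}\label{obs:lower}
Every kernel $U$ with $\int U=0$ satisfies $I(H,\gamma)\ge\rho\,(1-d(U))$.
In particular, $I(H,\gamma)\ge\rho$.
\end{obs}

Thus $I(H)=\rho$ forces these deficits to be nonnegative. The converse can fail,
because two components may gain by deviating in opposite directions.

\begin{exmp}
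If $d(U)=d(U')=0$, then
\[
 \Pi(X_U,X_{U'},1,\dots,1)=1-\frac{\langle X_U-1,X_{U'}-1\rangle}{M-1}\,.
\]
For the uniform weighting all deficits vanish. The constant kernels $U=1$ and
$U'=-1$ make the inner product equal to $-1$, so $I(H)>\rho$ for all $M$ and $N$.
\end{exmp}

The condition below excludes this effect. It singles out the function
$h(\omega)=\sum_{i,j}\omega_{ij}$, which is the direction in which $X_U$ moves
when a small constant of either sign is added to the zero kernel. Whenever
$d(U)<1$ we write
\[
 \delta_U=\frac{X_U}{1-d(U)}-1\,,
\]
so that $\langle\delta_U,1\rangle=0$.

\begin{defi}\label{def:stable}
Let $K$ be a positive integer. A weighting is {\it $K$-stable} if
$0\le d(U)\le\frac12$ holds for all kernels, and the kernels can be divided into
{\it near} and {\it far} ones in such a way that
\begin{enumerate}
\item[(S1)] every near kernel $U$ satisfies
\[
 \|\delta_U\|^2\le Kd(U)\quad\text{and}\quad
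 \min_{\alpha\in\mathbb R}\|\delta_U-\alpha h\|\le Kd(U)\,;
\]
\item[(S2)] any far kernels $U$ and $U'$, equal or not, satisfy
\[
 \langle\delta_U,h\rangle^2\le Kd(U)\quad\text{and}\quad
 \langle\delta_U,\delta_{U'}\rangle\ge1/K\,.
\]
\end{enumerate}
\end{defi}

\section{The main result on stable weightings}\label{sec:main}

In this section we prove that a $K$-stable weighting yields $I(H)=\rho$ when $M$
is large and $N$ is much larger (Proposition~\ref{prop:frame}). All estimates are
effective. The implicit constants, the positive constants called $c$, and the
thresholds for being large can be computed from $\mu$ and $K$. In the proof of
the proposition they may also depend, computably, on $M$.

We use the bounded differences inequality~\cite{McD} in the following form. If
a function $\Psi$ of $m$ independent random variables changes by at most $s$ when
one variable is altered, then
\begin{equation}\label{eq:mcd}
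 \E e^{\Psi}\le e^{\E\Psi+ms^2/8}
 \qquad\text{and}\qquad
 \PP(|\Psi-\E\Psi|\ge r)\le2e^{-2r^2/(ms^2)}\quad(r\ge0)\,.
\end{equation}

Our first lemma deals with the permanent. The second step of its proof compares
a product of different characteristic functions with a power of their mean.
Related approximations of permanents were studied by Roos~\cite{Roos}.

\begin{lemma}\label{lem:perm}
Let $\mu$ be $K$-stable and let $M$ be large. For any kernels $U_1,\dots,U_M$
the functions $X_i=X_{U_i}$ have the following properties.
\begin{enumerate}
\item[(i)] We have $\Pi(X_1,\dots,X_M)\le1$.
\item[(ii)] Suppose that $\Pi(X_1,\dots,X_M)\ge\frac12$, and prescribe
 $\omega_i\in\Omega$ arbitrarily for at most two indices $i$. This extends to a
 rearrangement $\omega_1,\dots,\omega_M$ of the list $\omega^1,\dots,\omega^M$
 in which $X_j(\omega_j)\ge\frac12$ for all other indices $j$.
\end{enumerate}
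\end{lemma}

\begin{proof}
We may assume $\Pi(X_1,\dots,X_M)\ge\frac12$ throughout. Put $d_i=d(U_i)$,
$\delta_i=\delta_{U_i}$, $Y_i=1+\delta_i$, and $T=\sum_i d_i$. Then
\begin{equation}\label{eq:XY}
 \Pi(X_1,\dots,X_M)\le e^{-T}\,\Pi(Y_1,\dots,Y_M)\,.
\end{equation}
Number the kernels so that $U_1,\dots,U_m$ are far and the others are near.

\smallskip\noindent{\it Step 1: Few kernels are exceptional.}
Choose $M$ elements of $\Omega$ independently, with distributions
$\mu Y_1,\dots,\mu Y_M$. Let $S\in\mathbb Z^\Omega$ record how often each matrix
is chosen. Summing over the rearrangements of the list we find
\begin{equation}\label{eq:local}
 \Pi(Y_1,\dots,Y_M)=\PP(S=M\mu)/p_0\,,
\end{equation}
where $p_0$ is the value of the numerator for $Y_1=\dots=Y_M=1$. Stirling's
formula gives $p_0\ge cM^{-D/2}$ with $D=|\Omega|-1$.

By~\eqref{eq:XY} and~\eqref{eq:local}, both $e^{-T}$ and $\PP(S=M\mu)$ are at
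least $p_0/2$. Hence $T=O(\log M)$. Moreover $\E S-M\mu=\mu\sum_i\delta_i$,
so~\eqref{eq:mcd}, applied to each coordinate of $S$, shows that
$\|\sum_i\delta_i\|=O(\sqrt{M\log M})$. By (S1) the near kernels contribute a
vector of norm at most $\sqrt{KMT}$ to this sum. By (S2) the far kernels
contribute a vector of norm at least $m/\sqrt K$. Consequently
\begin{equation}\label{eq:few}
 T=O(\log M)\qquad\text{and}\qquad m=O\bigl(\sqrt{M\log M}\bigr)\,.
\end{equation}

If $U_i$ is near and $d_i\le c$, then (S1) implies $Y_i\ge X_i\ge\frac12$
everywhere on $\Omega$. So this holds for all but $O(\sqrt{M\log M})$ indices.
For each exceptional index we still have $X_i(\omega)\ge\frac12$ for some
$\omega$, since $d_i\le\frac12$. Every matrix occurs at least $cM$ times in the
list. We may therefore serve the prescribed and the exceptional indices first
and distribute the rest of the list arbitrarily. This proves (ii).

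\smallskip\noindent{\it Step 2: The near kernels can be averaged.}
Let $Y=1+\delta$ be the mean of $Y_{m+1},\dots,Y_M$. By (S1) we have
$\|\delta\|^2=O(T/M)$, and in particular $Y\ge\frac12$. We claim that
\begin{equation}\label{eq:avg}
 \Pi(Y_1,\dots,Y_M)=\Pi(Y_1,\dots,Y_m,Y,\dots,Y)+O(T/M)\,.
\end{equation}

Fix $\omega^*\in\Omega$, and let $\theta$ range over the $D$-dimensional cube
$\{\theta\in[-\pi,\pi]^\Omega\colon\theta_{\omega^*}=0\}$. Set
$\varphi_i(\theta)=\sum_\omega\mu(\omega)Y_i(\omega)e^{\mathrm i\theta_\omega}$.
Then $\PP(S=M\mu)$ is a Fourier coefficient of $\prod_i\varphi_i$. Let $\varphi$
be the mean of $\varphi_{m+1},\dots,\varphi_M$, and put
$\varphi_{i,\tau}=(1-\tau)\varphi+\tau\varphi_i$ for $\tau\in[0,1]$. Writing
$\varphi_i-\varphi$ as the mean of the differences $\varphi_i-\varphi_j$ we obtain
\[
 \frac{\partial}{\partial\tau}\prod_{i>m}\varphi_{i,\tau}
 =-\frac{\tau}{M-m}\sum_{m<i<j}(\varphi_i-\varphi_j)^2
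 \prod_{l>m,\ l\ne i,j}\varphi_{l,\tau}\,.
\]
Here $|\varphi_i-\varphi_j|=O(\|\delta_i-\delta_j\|\,|\theta|)$, and
\[
 \frac1{M-m}\sum_{m<i<j}\|\delta_i-\delta_j\|^2\le\sum_{i>m}\|\delta_i\|^2\le KT\,.
\]
All characteristic functions have modulus at most $1$. At least $M/2$ of the
factors $\varphi_{l,\tau}$ belong to distributions bounded below by $\mu/2$, and
these have modulus at most $e^{-c|\theta|^2}$. So averaging the near kernels
changes $\PP(S=M\mu)$ by at most
\[
 O(T)\int|\theta|^2e^{-cM|\theta|^2}\dd\theta=O\bigl(TM^{-D/2-1}\bigr)\,.
\]
Division by $p_0$ gives~\eqref{eq:avg}.

\smallskip\noindent{\it Step 3: The far kernels do not help each other.}
For $i\le m$ put $z_i=\langle Y_i/Y,1\rangle$ and $Y_i'=Y_i/(z_iY)$. The product
$\prod_{i\le M}Y(J_i)$ does not depend on the rearrangement, whence
\begin{equation}\label{eq:split}
 \Pi(Y_1,\dots,Y_m,Y,\dots,Y)
 =e^{M\langle\log Y,1\rangle}\cdot\prod_{i\le m}z_i\cdot\E\prod_{i\le m}Y_i'(J_i)\,.
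\end{equation}
We show that the last factor is at most $1$. For $m\le1$ it equals $1$, so let
$m\ge2$. For any $\omega_1,\dots,\omega_m\in\Omega$ we have
\begin{align*}
 \PP(J_1=\omega_1,\dots,J_m=\omega_m)
 &=\prod_{i\le m}\frac{M\mu(\omega_i)-|\{j<i\colon\omega_j=\omega_i\}|}{M-i+1}\\
 &=e^{\Psi+O(m^3/M^2)}\prod_{i\le m}\mu(\omega_i)\,,
\end{align*}
where
\[
 \Psi=-\frac1M\sum_{j<i\le m}
 \Bigl(\frac{\mathbf 1[\omega_i=\omega_j]}{\mu(\omega_i)}-1\Bigr)\,.
\]
Thus the factor in question is $e^{O(m^3/M^2)}\,\E e^\Psi$, where now the
$\omega_i$ are independent and have the distributions $\mu Y_i'$. Since
$Y_i'=Y_i+O(\|\delta\|)$, condition (S2) yields
\[
 \E\Psi=-\frac1M\sum_{j<i\le m}\bigl(\langle Y_i',Y_j'\rangle-1\bigr)
 \le-\frac1{2KM}\binom m2\,.
\]
Altering one $\omega_i$ changes $\Psi$ by $O(m/M)$. By~\eqref{eq:mcd}
and~\eqref{eq:few} the factor is therefore at most
\[
 \exp\Bigl(-\frac1{2KM}\binom m2+O\Bigl(\frac{m^3}{M^2}\Bigr)\Bigr)\le1\,.
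\]

\smallskip\noindent{\it Step 4: The deficits pay for the remaining factors.}
As $\delta$ is small and has mean zero, we have
$\langle\log Y,1\rangle\le-\frac14\|\delta\|^2$ and
$z_i=1-\langle\delta_i,\delta\rangle+O(\|\delta\|^2)$. By (S1) there is a real
number $\alpha$ with $\delta=\alpha h+O(T/M)$, and then
$\alpha=O(\|\delta\|+T/M)$. So (S2) gives
$\langle\delta_i,\delta\rangle=O(\|\delta\|\sqrt{d_i}+T/M)$ for $i\le m$. It follows
that~\eqref{eq:split} is at most
\[
 \exp\Bigl(-\tfrac14M\|\delta\|^2
 +O\bigl(m\|\delta\|^2+\|\delta\|\sqrt{mT}+mT/M\bigr)\Bigr)
 \le e^{O(mT/M)}\le e^{T/2}\,.
\]
Combining this with~\eqref{eq:XY} and~\eqref{eq:avg} we arrive at
$\Pi(X_1,\dots,X_M)\le e^{-T}(e^{T/2}+T/2)\le1$.
\end{proof}

It remains to show that no graphon does better than the clean ones. That large
twin classes in $H$ force the host to imitate $H$ exactly is an idea we take
from the work of Hatami, Hirst and Norine on blow-ups~\cite{HHN}. Their theorem
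does not allow for small classes or free rectangles, so we give a full argument.

\begin{prop}\label{prop:frame}
From a weighting $\mu$ and a positive integer $K$ one can compute $M$ and $N$
such that, if $\mu$ is $K$-stable, the graph $H=H(\mu,M,N)$ satisfies $I(H)=\rho$.
\end{prop}

\begin{proof}
Take $M$ as in Lemma~\ref{lem:perm}. Choose rational numbers
$\eta\in(0,1/\ell)$ and $\zeta>0$ with
\begin{equation}\label{eq:consts}
 (6/\eta)^{\ell^2\eta}\le2^{1/4}\qquad\text{and}\qquad
 \zeta^{\eta^2}\le\tfrac14\ell^{-\ell}\,,
\end{equation}
and let $N$ be large and odd. By~\eqref{eq:rho} we have
$\rho\ge\ell^{-\ell N}N^{-O(1)}$.

Observation~\ref{obs:lower} gives $I(H)\ge\rho$. Since every graphon is a limit
of finite graphs~\cite{Lov}, it suffices to consider a $\{0,1\}$-valued graphon
$W$ with $\ti(H,W)\ge\rho$ and to prove $\ti(H,W)\le\rho$. An {\it embedding}
into $W$ is a point $x\in[0,1]^{V(H)}$ at which the integrand defining
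$\ti(H,W)$ equals $1$.

Given disjoint sets $(P_\lambda)_{\lambda\in\cL}$, call a pair
$(y,y')\in P_\lambda\times P_{\lambda'}$ {\it bad} if
$W(y,y')\ne\mathbf 1[\lambda\in\Gamma(\lambda')]$.

\begin{clm}
There is a partition $(P_\lambda)_{\lambda\in\cL}$ of $[0,1]$ into sets of measure
$1/\ell$ whose bad pairs have measure at most $\zeta$.
\end{clm}

\begin{proof}
Pick one vertex from each large class. Fix the images of these vertices so that
the embeddings extending this choice have measure at least $\rho$. The adjacencies
to the fixed images confine the other vertices of $C_\lambda$ to a set
$P'_\lambda$. These sets are disjoint because $\Gamma$ is injective.

Let $\theta$ be the largest proportion of bad pairs in a rectangle
$P'_\lambda\times P'_{\lambda'}$. Testing $(N-1)/2$ disjoint pairs of vertices
in that rectangle we see that
\[
 \rho\le(1-\theta)^{(N-1)/2}\prod_{\lambda\in\cL}|P'_\lambda|^{N-1}\,.
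\]
Hence $\sqrt{1-\theta}\,\prod_\lambda(\ell|P'_\lambda|)\ge1-O(\log N/N)$. Since
$\sum_\lambda|P'_\lambda|\le1$, this implies $\theta=O(\log N/N)$ and
$\ell|P'_\lambda|=1+O(\sqrt{\log N/N})$. Reassigning a set of measure
$O(\sqrt{\log N/N})$ produces the required partition.
\end{proof}

This partition does not see the small classes, but we can use it to locate them.
The {\it trace} of a point $y\in[0,1]$ is the set of all $\lambda\in\cL$ with
$\int_{P_\lambda}W(y,y')\dd y'>1/(2\ell)$. For $\kappa\in\cI$ let $V_\kappa$
consist of the points with trace $\Gamma(\kappa)$, and add all remaining points
to $V_{1,1}$. From now on the words proper and clean refer to this partition.

\begin{clm}\label{clm:rare}
If the images of two vertices of $H$ are fixed arbitrarily, then the improper
embeddings into $W$ extending this choice have measure at most
$\ell^{-\ell N}2^{-N/2}$ in $[0,1]^{n-2}$.
\end{clm}

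\begin{proof}
Split the pairs of vertices between any two distinct large classes into $N$
perfect matchings. By~\eqref{eq:consts}, the points $x$ that send at least
$\eta^2N$ pairs of one of these matchings to bad pairs have measure at most
\[
 \ell^2N\cdot2^N\zeta^{\eta^2N-2}=O(N)\,\ell^{-\ell N}2^{-N}\,.
\]

Let $x$ be any other improper embedding. It creates fewer than $\eta^2N^2$ bad
pairs between any two distinct large classes. For each $\lambda\in\cL$ choose
$\sigma\lambda\in\cL$ such that at least $\eta N$ vertices of $C_\lambda$ are sent
to $P_{\sigma\lambda}$. Every such choice satisfies the hypothesis of
Observation~\ref{obs:sym} and is thus a bijection. Changing one value of a
bijection destroys injectivity, so there is only one choice. Consequently all but
at most $\ell^2\eta N$ vertices of the large classes are sent to their
respective sets $P_{\sigma\lambda}$.

Extend $\sigma$ to a symmetry. Since $x$ is improper, there is a vertex
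$u\in C_\kappa$ such that the trace of $x_u$ differs from $\Gamma(\sigma\kappa)$,
say at the element $\sigma\lambda$. The points of $P_{\sigma\lambda}$ that are
joined to $x_u$ in the way $C_\lambda$ is joined to $u$ then have measure at most
$1/(2\ell)$.

There are $O(N)$ possibilities for $(\sigma,u,\lambda)$ and at most
$(3/(\ell\eta))^{\ell^2\eta N}$ possibilities for the set of misplaced vertices.
Disregard the misplaced vertices, the two fixed vertices, and $u$. Once $x_u$ is
known, every other vertex of a large class is confined to a set of measure
$1/\ell$, and those in $C_\lambda$ to a set of measure at most $1/(2\ell)$. The
embeddings under consideration therefore have measure at most
\[
 O(N)\Bigl(\frac3{\ell\eta}\Bigr)^{\ell^2\eta N}(2\ell)^{\ell^2\eta N+3}\,
 \ell^{-\ell N}2^{-N}\le O(N)\,\ell^{-\ell N}2^{-3N/4}\,.\qedhere
\]
\end{proof}

Let $W'$ be the clean graphon that agrees with $W$ on the free rectangles.

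\begin{clm}\label{clm:proper}
Every embedding into $W'$ is proper.
\end{clm}

\begin{proof}
The restriction of $W'$ to the small parts is bipartite. So each large class of
$H$, being a clique with at least three vertices, has a vertex that is sent to a
large part. Select one such vertex from every large class. By
Observation~\ref{obs:sym} the selected vertices are placed according to a
symmetry $\sigma$. If any other vertex $u\in C_\kappa$ is sent to $V_{\kappa'}$,
then its adjacencies to the selected vertices show that
$\Gamma(\kappa')=\Gamma(\sigma\kappa)$. Hence $\kappa'=\sigma\kappa$.
\end{proof}

Thus $\ti(H,W')$ is given by~\eqref{eq:clean}, or vanishes if some part is null.
By Lemma~\ref{lem:perm}(i) it is at most $\rho$. It remains to prove
$\ti(H,W)\le\ti(H,W')$.

Let $Z\subseteq[0,1]^2$ be the set on which $W$ and $W'$ differ, and let $\beta$
be its measure. Say that $x$ {\it meets} $Z$ if $(x_u,x_{u'})\in Z$ for some
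$u\ne u'$. The proper embeddings into $W$ are exactly the embeddings into $W'$
that do not meet $Z$. Therefore
\[
 \ti(H,W')-\ti(H,W)=A-B\,,
\]
where $A$ is the measure of the embeddings into $W'$ that meet $Z$, and $B$ is
the measure of the improper embeddings into $W$. By Claim~\ref{clm:proper} the
latter all meet $Z$, so Claim~\ref{clm:rare} gives
\begin{equation}\label{eq:loss}
 B\le n^2\beta\,\ell^{-\ell N}2^{-N/2}\,.
\end{equation}
In particular $B\le\rho/2$, and hence $\ti(H,W')\ge\rho/2$. The last two factors
of~\eqref{eq:clean} are at most $1$, so each of them is at least $\frac12$. This
shows that $\prod_\kappa|V_\kappa|^{n_\kappa}\ge\ell^{-\ell N}N^{-O(1)}$ and that
Lemma~\ref{lem:perm}(ii) applies to the kernels $U_1,\dots,U_M$ of $W'$.

To estimate $A$, choose $\kappa$ and $\kappa'$ such that
$Z\cap(V_\kappa\times V_{\kappa'})$ has measure at least $\beta/(5M)^2$. Fix
distinct vertices $u\in C_\kappa$ and $u'\in C_{\kappa'}$. Send every vertex of
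$H$, independently and uniformly, into the part that has the same index as its
class. On the free rectangles this produces independent matrices
$\omega_1,\dots,\omega_M$ with distributions $2^{-v^2}X_{U_i}$.

With probability at least $\beta/(5M)^2$ we have $(x_u,x_{u'})\in Z$. This event
involves at most two components. Whatever their matrices are,
Lemma~\ref{lem:perm}(ii) shows that the other matrices complete them to a
rearrangement of $\omega^1,\dots,\omega^M$ with probability at least
$2^{-(v^2+1)M}$. When both events occur, permuting the $M$ blocks of coordinates
turns $x$ into an embedding into $W'$ that meets $Z$. There are only $M!$ such
permutations, so
\[
 A\ge\beta\,\ell^{-\ell N}N^{-O(1)}\,.
\]
Comparing this with~\eqref{eq:loss} we conclude that $A\ge B$.
\end{proof}

\section{Verifying the condition for unsolvable equations}\label{sec:dioph}

Fix $Q\in\mathbb Z[y_1,\dots,y_k]$ and an upper bound $p\ge1$ on its degree. By
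a zero of $Q$ we mean a zero in $\mathbb N_0^k$. All implicit constants in this
section can be computed from $Q$, without knowing whether it has a zero.

A {\it density polynomial} is a polynomial with rational coefficients in
finitely many of the quantities $t(G,U)$. Products of densities are densities of
disjoint unions, so every density polynomial is a rational linear combination of
densities. Writing $r(x)=\int U(x,y)\dd y$, we shall use in particular
\[
 a=\int r(x)^2\dd x\,,\qquad
 b=\int\Bigl(\int U(x,y)\dd x\Bigr)^2\dd y\,,\qquad
 q=a+b+t(C_4,U)\,.
\]
The three summands of $q$ are nonnegative, and $(\int U)^2\le b$.

We begin with an estimate of the kind used by Lov\'asz~\cite{LovSid} in his work
on the local version of Sidorenko's conjecture. It will be responsible for (S1).

\begin{lemma}\label{lem:signed}
Every bipartite graph $G$ with at least two edges satisfies $|t(G,U)|\le q(U)$.
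\end{lemma}

\begin{proof}
One side of $G$ contains two vertices that are not isolated. By symmetry we may
suppose that they are columns. Integrating first over their variables produces
two functions $F_1$, $F_2$ of the row variables, and
$|t(G,U)|\le\int|F_1F_2|$. If the vertex giving rise to $F_i$ has degree $j$, then
\[
 \int F_i^2=\iint\Bigl(\int U(x,y)U(x,y')\dd x\Bigr)^j\dd y\dd y'\,.
\]
This equals $a$ for $j=1$ and is at most $t(C_4,U)$ for $j\ge2$. Now apply the
Cauchy--Schwarz inequality.
\end{proof}

Next we represent integers as multiplicities of eigenvalues. Power sums of
eigenvalues were used for undecidability proofs before, by Blekherman, Raymond
and Wei~\cite{BRW}.

\begin{lemma}\label{lem:encode}
One can compute density polynomials $f_0$, $f_1$, $f_2$ with the following
properties.
\begin{enumerate}
\item[(i)] If $Q$ has no zero, then $2f_0^4\le f_1^4+f_2^4$ holds for all kernels.
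\item[(ii)] If $Q$ has a zero, then some kernel satisfies $a=\frac14$,
 $b=f_1=f_2=0$, and $f_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $U$ as an operator on $L^2[0,1]$, and let $\xi_1,\xi_2,\dots$ be the
positive eigenvalues of $UU^*$, listed with multiplicity. Then $\sum_i\xi_i\le1$,
and $\sum_i\xi_i^j=t(C_{2j},U)$ for all $j\ge2$. Consider the density polynomial
\[
 s=\int\bigl(4r(x)^2-1\bigr)^2\dd x
\]
and the points $z_0=\frac14$ and $z_l=ls$ for $l\in[k]$. Define the polynomials
\[
 L(\xi)=\xi^2\prod_{j=0}^k(\xi-z_j)^2\qquad\text{and}\qquad
 L_l(\xi)=\frac{L(\xi)}{(\xi-z_l)^2}\quad(l\in[k])\,,
\]
and put $w_l=L_l(z_l)$, $w=w_1\cdots w_k$, and $R_l=\sum_iL_l(\xi_i)$. Since $L$
and $L_l$ are divisible by $\xi^2$, the expressions
\[
 f_1=\sum_iL(\xi_i)\qquad\text{and}\qquad
 f_2=w^p\,Q\Bigl(\frac{R_1}{w_1},\dots,\frac{R_k}{w_k}\Bigr)
\]
are density polynomials, the second one after cancelling denominators. We take
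$f_0=cw^{2p+4}$ for a small rational $c>0$.

For (i) we may assume $w>0$. The mutual distances of $0,z_0,\dots,z_k$ are
bounded, and each of them except $|z_0-0|$ occurs as a factor of $w$. So the
reciprocals of these distances are $O(1/w)$, and so are the numbers $1/w_l$.
Assign each $\xi_i$ to a nearest point among $0,z_0,\dots,z_k$. For $l\in[k]$ let
$u_l$ be the number of eigenvalues assigned to $z_l$. Each of them is at least
$z_l/2$, so $u_l=O(1/w)$.

If $\xi_i$ is not assigned to $z_l$, then $L_l(\xi_i)=O(w^{-2}L(\xi_i))$. If it
is assigned to $z_l$, then $f_1\ge L(\xi_i)\ge4^{-k-1}w_l(\xi_i-z_l)^2$, which
gives $L_l(\xi_i)=w_l+O(\sqrt{f_1/w})$. Summing over $i$, and using that $f_1$
and $w$ are bounded, we obtain
\[
 R_l/w_l=u_l+O\bigl(w^{-3}\sqrt{f_1}\bigr)\,.
\]
Both $R_l/w_l$ and $u_l$ are $O(1/w)$, so the mean value theorem yields
\[
 f_2=w^p\,Q(u_1,\dots,u_k)+O\bigl(w^{-2}\sqrt{f_1}\bigr)\,.
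\]
If $Q$ has no zero, then $|Q(u_1,\dots,u_k)|\ge1$, whence
$w^{p+2}=O(|f_2|+\sqrt{f_1})$. As $f_2$ is bounded, taking eighth powers gives
$w^{8p+16}=O(f_1^4+f_2^4)$. Thus (i) holds for a computable value of $c$.

For (ii) let $(u_1,\dots,u_k)$ be a zero of $Q$ and let $s>0$ be small. Let
$\psi_1,\psi_2,\dots$ be the Rademacher functions on $[0,1]$, and let $(\nu_j)$
be a finite sequence in which $ls$ occurs $u_l$ times for each $l\in[k]$. Set
\[
 U(x,y)=\tfrac12\psi_1(x)\sqrt{1+\sqrt s\,\psi_2(x)}
 +\sum_j\sqrt{\nu_j}\,\psi_{j+2}(x)\psi_{j+2}(y)\,.
\]
For small $s$ this is a kernel. Its first summand is $r(x)$, so $a=\frac14$,
$b=0$, and the density polynomial $s$ takes the chosen value. The functions
$r,\psi_3,\psi_4,\dots$ are orthogonal, and so are $1,\psi_3,\psi_4,\dots$. Hence
the positive eigenvalues of $UU^*$ are $\frac14$ and the numbers $\nu_j$. It
follows that $f_1=0$, that $R_l=u_lw_l$, and that $f_2=0$. Finally $w>0$ as soon
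as $ks<\frac14$.
\end{proof}

We now turn these polynomials into a weighting. The reason for using fourth
powers is that a single matrix entry can interfere with at most two of four
independent samples. This will give the first inequality in (S2).

\begin{prop}\label{prop:weight}
From $Q$ one can compute a weighting $\mu$ and a positive integer $K$ with the
following properties.
\begin{enumerate}
\item[(i)] If $Q$ has no zero, then $\mu$ is $K$-stable.
\item[(ii)] If $Q$ has a zero, then some kernel $U$ with $\int U=0$ has negative
 deficit.
\end{enumerate}
\end{prop}

\begin{proof}
Put $f_3=4a-1$ and
\[
 \Delta=b+q\cdot\bigl(f_1^4+f_2^4+f_3^4-f_0^4\bigr)\,.
\]
Write each of $q,f_0,\dots,f_3$ as a linear combination of densities of graphs
$G\subseteq[v_0]\times[v_0]$, for a suitable $v_0\ge2$. Let $v=5v_0$, so that a
matrix $\omega\in\Omega$ has five disjoint diagonal blocks of size $v_0\times v_0$.
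For $f=\sum_Gc_Gt(G,\cdot)$ let $f^{(j)}(\omega)$ be the value of
$\sum_Gc_G\chi_G$ at the $j^{\text{th}}$ block. Under $\E_U$ the blocks are
independent, and $\E_Uf^{(j)}=f(U)$. Therefore the function
\[
 g=\omega_{11}\omega_{21}+q^{(5)}\cdot
 \Bigl(\sum_{i=1}^3\prod_{j=1}^4f_i^{(j)}-\prod_{j=1}^4f_0^{(j)}\Bigr)
\]
satisfies $\E_Ug=\Delta(U)$.

The three graphs defining $q$ have at least two edges each. So $g$ is a
combination of functions $\chi_G$ with $|G|\ge2$, and $\E_0g=\E_0(gh)=0$. Choose a
rational $\eps>0$ with $\eps|g|\le2^{-9}$ and define
\[
 \mu=2^{-v^2}(1-\eps g)\,.
\]
This is a weighting with $\langle h,1\rangle=0$, and
\[
 d(U)=\eps\Delta(U)\le2^{-9}\,.
\]
The kernel from Lemma~\ref{lem:encode}(ii) has $\int U=0$ and
$\Delta=-qf_0^4<0$, which proves (ii).

Suppose from now on that $Q$ has no zero. Lemma~\ref{lem:encode}(i) implies
\begin{equation}\label{eq:Delta}
 \Delta\ge b+\tfrac13q\sum_{i=0}^3f_i^4\ge0\,.
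\end{equation}
Declare a kernel to be far if $a>\frac18$ and $b\le2^{-8}$, and near otherwise.

Let $U$ be near. Then $f_3^4\ge\frac1{16}$ or $b>2^{-8}$, and in both
cases~\eqref{eq:Delta} gives $q=O(d(U))$. By~\eqref{eq:X} and
Lemma~\ref{lem:signed} we have $X_U=1+\alpha h+O(d(U))$, where $\alpha=\int U$.
Hence $\delta_U=\alpha h+O(d(U))$. Since $\alpha^2\le b=O(d(U))$, condition (S1)
holds for large $K$.

Let $U$ be far. Then $q\ge\frac18$, so by~\eqref{eq:Delta} the numbers $\sqrt b$
and $f_i^2$ are $O(\sqrt{d(U)})$. We have
\[
 (1-d(U))\langle\delta_U,h\rangle=\E_Uh-\eps\,\E_U(gh)\,,
\]
and $|\E_Uh|\le v^2\sqrt b$. To estimate $\E_U(gh)$, consider one summand
$\omega_{jl}$ of $h$. One of the rows $1$ and $2$ differs from $j$, and integrating
over its variable first shows that
$|\E_U(\omega_{11}\omega_{21}\omega_{jl})|\le\sqrt b$. Furthermore, at least two of
the first four blocks involve neither row $j$ nor column $l$. These are
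independent of each other and of all remaining factors, so
\[
 \E_U\bigl(\omega_{jl}\,q^{(5)}f_i^{(1)}f_i^{(2)}f_i^{(3)}f_i^{(4)}\bigr)
 =O\bigl(f_i(U)^2\bigr)\,.
\]
Altogether $\langle\delta_U,h\rangle=O(\sqrt{d(U)})$, which is the first half
of (S2).

For the second half let $U$ and $U'$ be far, and consider the nonnegative function
$F\bigl((x,x'),(y,y')\bigr)=1+U(x,y)U'(x',y')$. Orthonormality of the functions
$\chi_G$ and two applications of Jensen's inequality give
\[
 \E_0(X_UX_{U'})=\sum_Gt(G,U)\,t(G,U')=t(K_{v,v},F)
 \ge t(K_{1,v},F)^v\ge t(K_{1,2},F)^{v^2/2}\,,
\]
where the centres of the stars are rows. Moreover,
\[
 t(K_{1,2},F)=1+2\Bigl(\int U\Bigr)\Bigl(\int U'\Bigr)+a(U)a(U')
 \ge1-2^{-7}+2^{-6}=1+2^{-7}\,.
\]
Since the deficits are nonnegative, we conclude that
\[
 1+\langle\delta_U,\delta_{U'}\rangle\ge\langle X_U,X_{U'}\rangle
 \ge(1-2^{-9})(1+2^{-7})\ge1+2^{-8}\,.\qedhere
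\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $Q$, compute $\mu$ and $K$ by Proposition~\ref{prop:weight}, and then $M$
and $N$ by Proposition~\ref{prop:frame}. Output $H=H(\mu,M,N)$ together with the
numbers $\rho$ and $\gamma$ from~\eqref{eq:rho} and~\eqref{eq:gamma}.

If $Q$ has no zero, then $\mu$ is $K$-stable. In this case
Observation~\ref{obs:lower} and Proposition~\ref{prop:frame} give
$\rho\le I(H,\gamma)\le I(H)=\rho$. If $Q$ has a zero, then
Observation~\ref{obs:lower}, applied to the kernel from
Proposition~\ref{prop:weight}(ii), gives $I(H,\gamma)>\rho$.
\end{proof}

\begin{rem}
The graphs used here arise from bipartite graphs by replacing some vertices by
cliques. Their complements are connected and have the same inducibility, so the
problem remains undecidable for connected graphs. The number $\rho$ is a lower
bound supplied by an explicit step graphon with values in $\{0,\frac12,1\}$, and
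this graphon is optimal if and only if $Q$ has no zero. (Indeed, the argument for
Claim~\ref{clm:proper} shows that its density is exactly $\rho$.) Hence it is also
undecidable whether a given construction is extremal.
\end{rem}

\end{document}
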